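\documentclass{article}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newenvironment{proof}{\noindent \emph{Proof. }}{\hfill \hbox{\rlap{$\sqcap$}$\sqcup$}\\}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ent}{\operatorname{Ent}}

\title{Hard-Sphere Mixtures in Space:\\ Phase Separation and Handedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider mixtures of finitely many sizes of hard spheres in $\R^3$, with no interaction except that spheres cannot overlap.
We prove that such a mixture can undergo a first-order phase transition at finite pressure.
We also prove that it can spontaneously break mirror symmetry: for an open set of radii and activities, there is a Gibbs measure which is invariant under translations and rotations but under no reflection.
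Both results follow from a construction which makes spheres assemble into rigid molecules of prescribed shapes.
The shapes are chosen so that two crystals of the same kind can be joined cheaply whatever their orientations, which makes a Peierls argument possible.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Colloids of different sizes, suspended in the same liquid, often refuse to stay mixed, even when they behave like hard spheres.
Since hard spheres have no energy, the cause must be entropy.
The usual explanation is the {\em depletion attraction} of Asakura and Oosawa \cite{AO54}: two large spheres which almost touch leave more room for the small ones.
Approximate theories and simulations indicate that this leads to phase separation \cite{BH91,DRE99}.

At infinite pressure, this is a question about densest packings.
Fernique \cite{Fer20} settled it for discs of radii $1$ and $\sqrt2-1$, showing that an excess of small discs forms a separate phase.
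Real samples, however, are three-dimensional and at finite pressure.
Defects then have positive density, and a crystal may slowly bend over large distances.
Knowing the densest packings does not tell whether phase separation survives.

Phase transitions in the continuum have been proven for non-additive mixtures, where unlike particles exclude each other at a larger distance than like ones \cite{Rue71}.
They are also known for specially designed attractive or many-body interactions \cite{LMP99,HJLP25,DRC26,OAI26}, and for hard particles shaped like zippers \cite{BLRW06}.
Hard-core mixtures on a lattice can demix \cite{FL92}.
For equal hard discs, a transition was recently proven in the hyperbolic plane \cite{BMP26}, by a method which relies on non-amenability.
For hard spheres in $\R^3$, the rigorous results concern the absence of transition at low density (see \cite{GJM26}).
We know of no proof of a transition there, whatever the number of sizes.

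This article gives such a proof.
Section~\ref{sec:results} states the two main results: a mixture can separate into phases of different compositions (Theorem~\ref{th:first}), and it can choose a handedness (Theorem~\ref{th:chiral}).

Section~\ref{sec:bonds} shows that the depletion attraction can be programmed: by adding smaller spheres, one gives any chosen pair of sizes a contact attraction of any chosen strength.
Section~\ref{sec:molecules} uses this to make spheres assemble into molecules of arbitrary shapes (Proposition~\ref{prop:assembly}).
Giving each site of a structure its own species is an idea from algorithmic self-assembly \cite{RW00}, but here the sites can only be told apart by their radii.
Section~\ref{sec:tiles} chooses the shapes.
There are two kinds of tiles, which fit badly together, and for each kind a stock of pieces which repair its grain boundaries.

Section~\ref{sec:peierls} contains the Peierls argument.
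As in Pirogov--Sinai theory \cite{Zah84}, the point is to bound the free energy of a region occupied by one phase.
We cannot expand around a crystal, so we cover space with random translates of the region, as in Matheron's dead leaves model \cite{Mat68}.
The entropy is controlled by the argument behind Shearer's inequality \cite{CGFS86}, which is used in another way in the Peierls argument of \cite{PS17}.

The number of sizes we need is finite but huge.
The cases of one and two sizes remain open.

%%%%%%%%%%%%%%%%%%%%%
\section{Statement of the results}
\label{sec:results}

A {\em mixture} is a finite set of {\em species}, with pairwise distinct radii and with {\em activities} $z_1,\ldots,z_k>0$.
A {\em packing} is a set of interior-disjoint spheres with these radii.
On a cubic torus, the mixture is described by independent Poisson processes of centers, of intensities $z_1,\ldots,z_k$, conditioned to form a packing.
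Its partition function is
$$
\Xi=\sum_{N_1,\ldots,N_k\geq0}\ \prod_i\frac{z_i^{N_i}}{N_i!}\int \mathbf 1\{\textrm{the spheres form a packing}\}\,dx ,
$$
and its {\em pressure} is the limit of $\log\Xi$ divided by the volume.
A {\em Gibbs measure} is a law on packings of $\R^3$ which, in each bounded region and given the outside, is this same conditioned Poisson law.

We use the following standard facts \cite{Rue69,Geo11}.
The pressure exists and is convex in the $\log z_i$.
Where its derivative in $\log z_i$ exists, the number of spheres of species $i$ per unit volume converges to it in probability.
The laws on large tori have local limit points, which are translation-invariant Gibbs measures, and the ergodic components of these are Gibbs measures too.

\begin{theorem}
\label{th:first}
There is a mixture of finitely many sizes of hard spheres in $\R^3$ whose pressure is not differentiable in the activities.
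At the singular point, two translation-invariant Gibbs measures have different compositions.
The vectors of radii for which this happens form a set with non-empty interior.
\end{theorem}

By Legendre duality, the free energy at fixed densities is affine along a segment: this is phase separation.
The second result needs no tuning of the activities.

\begin{theorem}
\label{th:chiral}
For some $k$, there is a non-empty open set of radii and activities of $k$ species for which the mixture has a Gibbs measure invariant under every orientation-preserving isometry of $\R^3$, and under no orientation-reversing one.
\end{theorem}

In particular, the Gibbs measure is not unique anywhere in this open set.
Throughout, $C$ and $c$ denote positive absolute constants, except that $c$ is a curvature in the proof of Lemma~\ref{lem:beads}.

%%%%%%%%%%%%%%%%%%%%%
\section{Programmed bonds}
\label{sec:bonds}

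\subsection{The solvent}

The smallest species, of radius $r$ and activity $z$, is called the {\em solvent}.
It is chosen last: all the other radii are fixed, $r\to0$, and $o(\cdot)$ refers to this limit.
Fix $\Lambda\geq1$ and give each other species a real {\em cost} $\mu_i$.
The {\em energy} of a packing $\omega$ of these species is
$$
E(\omega)=\sum_{\textrm{spheres}}\mu_i-\frac1\Lambda\sum_{\textrm{pairs}}\frac{aa'}{a+a'}\Big(1-\frac{g}{2r}\Big)_+^2 ,
$$
where $a,a'$ are the radii of the pair and $g$ is the gap between the two spheres.
The terms subtracted are called {\em bonds}.
Choose $z$ so that
$$
\beta:=4\pi\Lambda zr^2=r^{-1/2}.
$$
Cut the torus into cubic {\em cells} of a fixed side $L\geq1$.
Let $\mathbb Q$ be the Poisson law with unit intensity for each species other than the solvent.

\begin{lemma}
\label{lem:solvent}
There are numbers $u_i$, independent of the costs, with the following property.
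If $z_i=e^{u_i-\beta\mu_i}$, then integrating out the solvent gives each packing a weight proportional to $\exp(-\beta E-\sum_yG_y)$ with respect to $\mathbb Q$.
The sum is over the cells, the $G_y$ are translates of each other, and $|G_y|=o(\beta)$.
Modifying the packing more than $\ell$ cells away from $y$ changes $G_y$ by at most $2^{-\ell}o(\beta)$.
These bounds are uniform over large tori.
\end{lemma}

\begin{proof}
Since $zr^3=O(r^{1/2})$, the Mayer expansion of the solvent converges \cite{Pen67} (see \cite{JT20} for its use in mixtures).
The logarithm of the partition function in a set $A$ is $\sum_k\frac{z^k}{k!}\int_{A^k}\varphi_k$.
Here $\varphi_k$ vanishes unless the $k$ spheres form a connected overlapping cluster, and
$$
\int|\varphi_k|\,dx_2\cdots dx_k\leq k^{k-2}(32\pi r^3/3)^{k-1}.
$$
Let $\lambda$ be the signed measure $\sum_k\frac{z^k}{k!}\varphi_k\,dx$ on clusters, and let $N$ be the number of spheres of $\omega$ that a cluster meets.
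The presence of $\omega$ multiplies the partition function of the solvent by
$$
\exp\Big(-\int\mathbf 1\{N\geq1\}\,d\lambda\Big)=\exp\Big(-\int N\,d\lambda+\int(N-1)_+\,d\lambda\Big).
$$
The first integral is a sum of one constant $u_i$ per sphere, up to a correction which vanishes exponentially with the size of the torus.

Consider the second one.
For $k=1$, it is $z$ times the sum of the pairwise intersection volumes of the spheres enlarged by $r$, since no three of these meet.
Such a volume is $\pi(2r-g)_+^2\,aa'/(a+a')+O(r^3)$, which gives the bonds.
For $k\geq2$, we have $N=O(k)$, and $N\geq2$ confines the first point of the cluster to a volume $O(k^2r^2)$ per cell.
These terms thus contribute at most $\sum_{k\geq2}O(k^3zr^2)(Czr^3)^{k-1}=o(\beta)$ per cell.
A cluster which spans $\ell$ cells has at least $c\ell/r$ points, whence the last bound.
\end{proof}

Multiplying the $z_i$ by bounded factors only changes the $G_y$.
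We also allow the actual radii to differ by less than $r^3$ from the nominal ones.
This affects neither the above proof nor the limiting arguments below, and it will give the open sets in both theorems.

\subsection{Beads}

Consider finitely many {\em base} species, such that
\begin{itemize}
\item[$(*)$] if two pairs of base radii (repetitions allowed) have the same sum, then their products differ by a factor less than $2$.
\end{itemize}
Prescribe a {\em strength} $J\geq0$ for each pair of distinct base species.
For large $\Lambda$, the bonds between base spheres are negligible.
We now add spheres which simulate bonds of strength $J$.

\begin{lemma}
\label{lem:beads}
For every $\Lambda$, one can add finitely many smaller species, the {\em beads}, with positive costs, such that the following holds for small $r$.
Say that two base spheres {\em touch} if their gap is at most $h(r)$, for a suitable $h(r)\to0$.
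A local rule distributes among the beads their costs and all the bonds which involve a bead.
What a bead receives is its {\em share}.
Each bead is either {\em attached} to a pair of touching base spheres or {\em stray}, and:
\begin{itemize}
\item[(a)] the share of a stray bead is at least $1/100$ of its cost;
\item[(b)] the beads attached to a pair of strength $J$ have total share at least $-J-O(1/\Lambda)$ and total cost at most $CJ$;
\item[(c)] their shares only involve bonds with this pair, with each other, and with stray beads, and the bonds of this last kind at a given stray bead add up to at most twice its cost;
\item[(d)] in any packing of base spheres, one can attach beads to each tangent pair with total share at most $-J+O(1/\Lambda)$.
\end{itemize}
The constants in $O(1/\Lambda)$ depend only on the base radii.
\end{lemma}

\begin{proof}
Beads come in successive {\em generations}, each much smaller than all the previous spheres, which we call its {\em walls}.
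Each generation serves one pair of base species, of curvatures $a,b$.
Let $s=a+b$.

Take two tangent spheres with these curvatures and invert at their common point.
They become parallel planes.
The spheres tangent to both become equal, and are labelled by a position $x\in\R^2$, measured in units of their diameter.
Before the inversion, the sphere at $x$ has curvature
\begin{equation}
\label{eq:curv}
c(x)=s|x|^2-ab/s .
\end{equation}
Let $\mathbb T$ be the unit triangular lattice.
Choose $t\in[0,1]^2$ with coordinates algebraically independent over the field generated by the previous radii.
The generation has one species of curvature $c(x)$ for each $x\in\mathbb T+t$ with $T\leq|x|\leq(1+\gamma)T$.
Here $\gamma$ is a small absolute constant and $T$ is very large.
A bead of curvature $c$ costs $6.9$ {\em units}, a unit being $1/(2c\Lambda)$.
A bond with a wall is at most $2$ units, and a bond within the generation is at most $1$ unit, up to a relative error $O(\gamma)$.

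\emph{Shares.}
The {\em neighbors} of a bead are the beads of its generation with which it has a bond.
A bead is {\em wedged} if it has bonds with two walls.
As $\gamma\to0$, $T\to\infty$ and $r\to0$, the picture around a bead tends to a packing of equal spheres and half-spaces.
The following facts hold in this limit, hence near it by compactness.
A bead has bonds with at most two walls.
It has at most $12$ neighbors \cite{SW53}, and at most $9$ if it has a bond with a wall \cite{FT81}.
A neighbor of a wedged bead lies in the same slit, so it has no other wall.
Both it and the wedged bead have at most $6$ neighbors.

Each bead receives its cost and its bonds with walls.
A bond between neighbors is split equally, unless exactly one of them is wedged, in which case this one receives a quarter.
Call a bead {\em full} if it is wedged and has six wedged neighbors.
The bonds received by a bead which is not full are at most, in units and up to $O(\gamma)$,
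$$
\tfrac{12}2,\qquad 2+\tfrac92,\qquad 2+6\cdot\tfrac34\qquad\textrm{or}\qquad 4+\tfrac52+\tfrac14 .
$$
Its share is thus at least $0.1$ unit.

\emph{Full beads only occur where intended.}
Letting $r\to0$, consider a full bead with exact tangencies, between walls of curvatures $a',b'$.
Let $s'=a'+b'$.
If the walls were disjoint, an inversion would make them concentric.
The seven beads would then be equal and centered on a sphere, and six of them could not touch the seventh.
So the walls are tangent, and the beads have positions $x'$ and $x'\pm e_i$, with three unit vectors $e_i$ at $120^\circ$.
Let $x$ and $x_i^\pm$ in $\mathbb T+t$ label their species.
Applying \eqref{eq:curv} to both pairs of walls gives
$$
s\big(|x_i^+|^2+|x_i^-|^2-2|x|^2\big)=2s' .
$$
This is a polynomial identity in $t$.
Hence $x_i^\pm=x\pm d_i$ with $d_i\in\mathbb T$, and $s'=s|d_i|^2$ is an integer multiple of $s$.
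In particular the walls are base spheres, for otherwise $s'$ would be transcendental over the base radii.
First differences give $s'x'\cdot e_i=s\,x\cdot d_i$.
As $|x'|^2=\frac23\sum_i(x'\cdot e_i)^2$, the equality
$$
s'|x'|^2-a'b'/s'=s|x|^2-ab/s
$$
is another polynomial identity in $t$.
Evaluating it where $x=0$ gives $a'b'/s'=ab/s$.
The two pairs of radii thus have the same sum, and their products have the integer ratio $s'/s$.
By $(*)$, they are the same pair.

By compactness there is $h(r)\to0$ such that the walls of a full bead always have the intended species and a gap at most $h(r)$.
Call a bead attached if it is wedged between two touching walls of the intended species.
This proves (a) and (c).

\emph{Counting.}
With exact tangencies, a full bead has share $-0.1+O(1/T)$ units.
In the inverted picture, the full beads between two given walls own disjoint regular hexagons of area $\sqrt3/2$.
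Their total share is thus at least $-\gamma_0/(s\Lambda)$, where
$$
\gamma_0=\tfrac{0.1}{2}\cdot\tfrac2{\sqrt3}\cdot2\pi\log(1+\gamma),
$$
up to an error which vanishes as $T\to\infty$.
This bound persists for small $r$, by compactness.
It is attained, up to a similar error, by placing each species at its own position $x$.
The total cost of the wedged beads is at most $C\gamma_0/(s\Lambda)$, since they have disjoint discs of diameter $1$ near the annulus.

Give $\lfloor Js\Lambda/\gamma_0\rfloor$ generations to each pair, and take $T$ so large in the $g$-th generation that its errors are below $2^{-g}/\Lambda$.
Different generations lie at very different distances from the point of tangency, and no third base sphere comes that close.
This proves (b) and (d).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%
\section{Molecules}
\label{sec:molecules}

A {\em body} is the closure of a bounded connected open set whose boundary has zero volume.
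The {\em depth} of a point in a body is its distance to the complement.

\begin{proposition}
\label{prop:assembly}
Let finitely many bodies $K$ with weights $v(K)\geq0$ be given, and let $0<\eps<1/10$.
There are species, costs and $\Lambda$ such that the following holds for small $r$.
Every packing is partitioned into {\em molecules}, {\em fragments}, {\em loose parts} and single {\em frame spheres}, together called {\em objects}.
The energy $E$ is a sum of energies of objects.
These rules are local and commute with isometries.
\begin{itemize}
\item[(M1)] Each molecule has a body, which is an isometric copy of some $K$.
It has a {\em frame}, made of frame spheres, and it lies with its frame within $\eps$ of its body.
No point has depth $\eps$ in the bodies of two molecules.
Each fragment also has a frame, and lies with it within $\eps$ of a copy of some $K$.
Loose parts have diameter less than $\eps$.
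\item[(M2)] Fragments and loose parts carry a penalty $X>0$, with $X=1$ for fragments.
Up to errors totalling at most $\eps$ over the objects which meet any unit cube, a molecule has energy at least $-v(K)$, a fragment or loose part at least $X$, and a frame sphere $0$.
\item[(M3)] Remove any set of objects, sparing the frames of the remaining molecules and fragments.
Call a unit cube {\em cut} if it is within distance $1$ of both a removed and a remaining sphere.
The new energy exceeds the sum of the former energies of the remaining objects by at most $\eps$ per cut cube, plus $C$ times the penalties of the loose parts which meet cut cubes.
\item[(M4)] Inside any isometric copy of $K$, one can place a molecule and its frame with energy at most $-v(K)+\eps$.
This remains true if each sphere is moved by at most $r^3$.
\item[(M5)] Each $K$ has a {\em root} species, present once in each of its molecules.
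Any other root sphere accounts for a penalty at least $1$.
Lowering the cost of the root by $h\in[-1,1]$ raises $v(K)$ by $h$, and leaves the above statements valid.
\end{itemize}
\end{proposition}

It will matter that the constant $C$ in (M3) does not depend on the bodies or on $\eps$.
The rest of this section proves the proposition.

\subsection{The frame}

The following lemma is proven in Appendix~\ref{sec:routing}.

\begin{lemma}
\label{lem:routing}
Let $B_1,\ldots,B_k$ be disjoint solid unit spheres in a connected open set $O$.
For every large $R$, there is a packing in $O$ by spheres of radius $1/R$, the {\em balls}, and $k$ unit spheres, the {\em ballasts}, which tend to the $B_j$ as $R\to\infty$, with the following structure.
The balls are centered at the vertices of a sequence of regular tetrahedra of edge $2/R$.
Each tetrahedron is the reflection of the previous one in a face, and brings one new ball.
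Each ballast is tangent to the three balls of a face which belongs to only one tetrahedron.
There is no other tangency.
\end{lemma}

We apply it, scaled by $\varrho=\eps/100$, to the interior of each $K$.
The $B_j$ are centered at the points of the grid $2.1\varrho\,\Z^3$ which have depth at least $\eps/2$.
All the bodies use the same large $R$, and different species.
For the next two subsections, we take the radius of the balls as the unit of length, so that ballasts have radius $R$.

A {\em cage} is a set of four mutually tangent spheres of the frame.
It is {\em regular} if it has no ballast.
The cages form a tree, rooted at the first one, in which a parent and a child share three balls, called a {\em window}.

Give the balls colors $u\in\{1+5^j/1000:\ j=0,1,2,3\}$, so that each regular cage has all four colors.
Change the radius of each ball to $1+\delta u'$, with $u'$ generic and within $10^{-5}$ of its color.
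Change the radius of each ballast generically by less than $\delta$.
The number $\delta>0$ is very small.
The tangencies can be kept, since each sphere is placed against three earlier ones.
Each sphere of the frame is now its own species, of cost $0$.

\subsection{Keys, plugs and bridges}

We add three kinds of {\em parts}, each part being its own species.
The numerical values are those of the limit $\delta=0$, $R=\infty$.
\begin{enumerate}
\item Each cage has a {\em key}, the inner sphere tangent to its four spheres.
Its radius $\rho$ is $p=\sqrt{3/2}-1\approx0.225$ in a regular cage, and $1/3$ otherwise.
Its distance from the plane of a window is $H=\sqrt{(1+\rho)^2-4/3}$, that is, $1/\sqrt6$ or $2/3$.
\item Each window has a {\em plug}, the small sphere tangent to its three balls and to the key of the parent.
Its radius is $q\approx0.155$.
Its center is at distance $z_0\approx0.028$ from the plane of the window, on the side of the parent.
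\item Each window has a {\em bridge}, whose diameter is the shortest segment from the plug to the key of the child.
Its radius is about $0.028$ if the child is regular, and $0.103$ otherwise.
\end{enumerate}
The parts lie in the interstices and have no other tangency.

For a generic frame their radii are distinct.
Indeed, the key of a cage and the bridge leading to it depend effectively on the last sphere of this cage, and on no later one.
By Soddy's relation, the curvature of a plug is the sum of those of the key and of the window, minus that of the fourth ball.
It thus depends effectively on the four balls of the parent, and differently for different windows.
Condition $(*)$ holds because the pairwise sums of $0.028$, $0.103$, $0.155$, $0.225$, $1/3$, $1$ and $R$ are distinct.

Let $J_4=3+\max v(K)$, and take $J_1\gg J_2\gg J_3\gg J_4$, with large absolute ratios.
The non-zero strengths of Lemma~\ref{lem:beads} tie each part to its {\em partners}, which are the following species.
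\begin{center}
\begin{tabular}{l|l}
part & partners and strengths\\ \hline
regular key & each ball of the cage: $J_1$ times its color\\
other key & each ball of the cage: $J_1$; the ballast: $1.5J_1$\\
plug & each ball of the window and the key of the parent: $J_2$\\
bridge & the plug: $J_3$; the key of the child: $12J_3$
\end{tabular}
\end{center}
The {\em quota} of a part is the sum of the strengths in its row.
A plug costs its quota, and a bridge its quota minus $2J_4$.
A key costs its quota plus $J_4$ times the degree of its cage in the tree.
The first key is the root, and we subtract $v(K)$ from its cost.

In an arbitrary packing, the {\em income} of a part is the total strength of its contacts with spheres of its partner species.
Frame spheres are {\em sound}.
A part is sound if its income equals its quota and all the partners it touches are sound.

\subsection{Sound parts}

\begin{lemma}
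\label{lem:sound}
Let $R$ be large, then $\delta$ and $r$ small enough.
If a part of kind $j\in\{1,2,3\}$ touches only sound partners, then it is sound or its income falls short of its quota by at least $cJ_j$.
Link each sound part to the parts among the partners it touches.
Then each connected component is a copy of a connected subset of the parts of one design, and its position tends to an isometric copy of the designed one as $\delta,r\to0$.
\end{lemma}

\begin{proof}
By compactness, we may assume that contacts are exact and, except when dealing with colors, that $\delta=0$.
The numerical inequalities below are strict or have a single equality case, so they may be checked for $R=\infty$.

\emph{Keys.}
Let disjoint spheres of radii $a_i$ touch a sphere of radius $\rho$ in the unit directions $e_i$.
Then
\begin{equation}
\label{eq:angles}
e_i\cdot e_j\leq1-2x_ix_j,\qquad x_i=\frac{a_i}{a_i+\rho},
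\end{equation}
with equality for tangent spheres.
If $\rho<\sqrt2-1$, these products are negative for frame spheres, so there are at most four of them.
For four spheres, $|\sum e_i|^2\geq0$ yields $\sum_{i<j}x_ix_j\leq4$.
In the designed position of a regular key, this sum is $4-O(\delta^2)$.
Four balls whose colors have a larger sum than in the cage would increase it by at least $c\delta$, so they cannot all touch the key.
By uniqueness of base $5$ expansions, four colors have the same sum as in the cage only if they are distinct.
Three colors have a sum less than $4$.
This proves the first claim for regular keys, and shows that a sound one touches one ball of each species of its cage.

A key of radius $1/3$ which touches two ballasts lies in a slit too narrow for a ball.
Its income thus reaches $4.5J_1$ only with three balls and one ballast, and is otherwise at most $4J_1$.

In both cases, the designed directions $e_i^0$ satisfy $\sum\lambda_ie_i^0=0$ for some $\lambda_i>0$.
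Around a sound key, \eqref{eq:angles} gives $0\leq|\sum\lambda_ie_i|^2\leq|\sum\lambda_ie_i^0|^2=0$.
Equality holds throughout, so the four spheres form a cage congruent to the designed one.

Put a sound regular key at the origin.
Every $x$ satisfies $x\cdot e_i\geq|x|/3$ for some $i$.
A sphere of radius $\rho'$ centered at $x$ and disjoint from the cage thus has
$$
|x|^2-\tfrac23\sqrt{3/2}\,|x|+\tfrac32\geq(1+\rho')^2 .
$$
Hence any other regular key has $|x|\geq2/\sqrt6>0.81$, and any ball outside the cage has $|x|>2$.
Similarly, put a sound key of radius $1/3$ at the origin.
A second such key must avoid the ballast, so $x\cdot e_i\geq\sqrt3|x|/4$ for one of the three balls, and $|x|\geq2/\sqrt3$.
These distances show that no plug or bridge touches two sound keys of the same species.

\emph{Plugs.}
A plug which touches no key touches at most three balls, since $q<p$.
If it touches a sound key, the balls it touches are within $p+2q+1<2$ of this key, so they belong to its cage.
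This proves the first claim for plugs.
A sound plug occupies its designed position in the cage of its key.

\emph{Bridges.}
Let a bridge touch a sound plug and a sound key $P'$ of its partner species.
Use coordinates $(x,\eta)\in\R^2\times\R$ centered on the window, with the plug at $(0,z_0)$ and $P'$ at $(x,\eta)$.
Since $P'$ avoids the three balls and is linked to the plug by the bridge,
$$
H^2+\tfrac2{\sqrt3}|x|\ \leq\ |x|^2+\eta^2\ \leq\ H^2+2z_0(H+\eta).
$$
It follows that $\eta\geq-H$, that $|x|\leq\sqrt3z_0(H+\eta)<0.07$, and then that $|\eta|\geq H$.
If $\eta\geq H$, then $P'$ overlaps the key of the parent.
Hence $(x,\eta)=(0,-H)$.

So $P'$ touches the three balls of the window, which therefore belong to its cage.
The bridge is aligned with the plug and $P'$, and it cannot touch a second sound plug of that species.
A bridge which touches no key touches at most $12$ plugs.
This proves the first claim for bridges.

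We have shown that, around a sound part, there is a single possible position for a sound part of each species linked to it in the design.
Each component thus maps to the designed tree of parts in a locally injective way, hence injectively.
Its geometry is the designed one, window after window.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:assembly}}

Take $\Lambda$ large, and add the beads of Lemma~\ref{lem:beads}.
The number of base spheres per unit volume does not depend on $\Lambda$.
So the bonds between base spheres and the terms $O(1/\Lambda)$ can all be counted as errors in (M2) and (M3).

Beads attached to a part and one of its partners go with this part.
Together they have energy at least its cost minus its income, up to such errors.
A component of Lemma~\ref{lem:sound}, with its beads, is a molecule if it contains all the parts of its design, and a fragment otherwise.
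Its frame is made of the cages of its keys.
An unsound part with its beads, or a single stray bead, is a loose part.

Up to errors, each sound key brings at least $J_4$ per window of its cage, and each sound bridge cancels $2J_4$.
The root brings a further $-v(K)$.
A molecule thus has energy at least $-v(K)$.
A fragment lacks a bridge at one of its windows, so its energy is at least $J_4-v(K)\geq2$.

Each part touches boundedly many others.
Let each unsound key pay $CJ_2$ to every plug or bridge which touches it, and each unsound plug pay $CJ_3$ to every such bridge.
By Lemma~\ref{lem:sound} and the choice of the $J_j$, an unsound part of kind $j$ is left with an energy at least $cJ_j$.
We can thus take as penalty of any loose part a small absolute multiple of its total cost, and this is at least $2$ for an unsound key.
This proves (M2) and (M5).

When objects are removed, a remaining loose part can at worst lose all its bonds and payments, and these are at most $C$ times its penalty.
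A remaining molecule or fragment only loses, besides errors, bonds with stray beads, which Lemma~\ref{lem:beads}(c) controls.
This proves (M3).

For (M4), take the design with the beads of Lemma~\ref{lem:beads}(d), and dilate the centers by $1+r^2$.
All the tangencies become gaps of order $r^2$.

The body of a molecule is placed by the isometry which best matches the first cage.
It remains to check that no point has depth $\eps$ in two bodies.
Around such a point, each molecule has ballasts of radius about $\varrho$, close to a cubic grid of step $2.1\varrho$.
The covering radius of this grid is less than $1.9\varrho$.
Each ballast of the first molecule near this point therefore overlaps one of the second, so they are the same sphere.
The two molecules thus have the same design and share four non-coplanar labelled ballasts.
As $\delta,r\to0$ their positions merge and their roots overlap, so they are the same molecule.
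This proves (M1).

%%%%%%%%%%%%%%%%%%%%%
\section{Two kinds of tiles}
\label{sec:tiles}

\subsection{Tiles and joints}

Let $f(x)=x(1-x)(x+2)$, and let $g$ be either $f$ or $g(y)=y(1-y)(y+3)$.
For small $\lambda>0$, replace the faces of the unit cube by copies of the graph $z=\lambda f(x)g(y)$ over $[0,1]^2$.
We use equal translates for opposite faces, and cyclic permutations of the coordinates for the three directions.
The resulting {\em tile} has volume $1$, and its translates by $\Z^3$ form the {\em standard tiling}.
We use two {\em types} of tiles.
\begin{itemize}
\item For Theorem~\ref{th:first}, $g=f$ and the two types have different values of $\lambda$.
Each tile is its own mirror image.
\item For Theorem~\ref{th:chiral}, $g\neq f$.
Type $1$ is this tile, up to orientation-preserving isometries, and type $2$ is its mirror image.
\end{itemize}
A {\em crystal} is an isometric copy of a standard tiling.

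Suppose that an isometry maps the irreducible surface $z=\lambda f(x)g(y)$ onto $z=\lambda'f(x)g(y)$.
It preserves the leading form $x^3y^3$ up to a factor, so it maps $z$ to $\pm z$ plus a constant and permutes the two other axes.
Evaluating at a root of $f$ shows that the constant is zero.
The sets of roots $\{-2,0,1\}$ and $\{-3,0,1\}$ have no symmetry and are not congruent.
Hence $\lambda=\lambda'$, and the isometry is the identity or, if $g=f$, the exchange of $x$ and $y$.
This has two consequences:
\begin{itemize}
\item[(T1)] faces of different types meet in a set of dimension at most $1$;
\item[(T2)] two interior-disjoint tiles which share a piece of face are neighbors in one crystal.
\end{itemize}

Let the side $L$ of the cells be a large integer.
Take a cell, a type, and a crystal $\Gamma$ of this type.
Declare each side of the cell to be {\em inherited}, {\em matched} or {\em open}.
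Form the union of the following tiles of this type, omitting those centered within $30$ of an edge of the cell:
\begin{itemize}
\item the standard tiles centered in the cell, more than $10$ away from the inherited and open sides;
\item the tiles of $\Gamma$ centered in the cell, within $20$ of an inherited side.
\end{itemize}
Here tiles of $\Gamma$ centered within $1/10$ of a side, on either side of it, may be included or not.
A {\em piece} is the main connected component of the interior of this union.
It contains all the above tiles centered more than $100$ away from the edges, as one sees by stepping inwards from tile to tile in $\Gamma$.

Let $\xi>0$ be a small absolute constant.
In each piece, choose a body which contains all its points of depth $\xi$ and all but $1$ of its volume.
This body still fits, with a margin, if $\Gamma$ moves slightly.
By compactness, finitely many such bodies serve for all $\Gamma$, with a common margin.
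We call them {\em joints}.

We apply Proposition~\ref{prop:assembly} to the tiles, with weight $1$, and to the joints, with weight $\vol(K)-1$.
For Theorem~\ref{th:chiral} we only list type $1$, since mirror images come for free.
For Theorem~\ref{th:first}, we raise the weight of the tile of type $1$ by $h\in[-h_0,h_0]$.

\subsection{Waste}

The torus has $n^3$ cells.
A molecule is located at the centroid of its body, and any other object at the centroid of its centers.
For a cell $y$, define
$$
e_y=L^3-\sum_{\textrm{molecules}}\vol(K\cap y)+\sum_{\textrm{objects located in }y}\big(\textrm{energy}+\vol(K)\big),
$$
where $\vol(K)$ is $0$ for an object which is not a molecule.
Then $\sum_ye_y=E+n^3L^3$.
By Lemma~\ref{lem:solvent}, the law of the packing is $Z^{-1}e^{-H}\mathbb Q$, where
$$
H=\sum_yH_y,\qquad H_y=\beta e_y+G_y ,
$$
and $H=\infty$ if two spheres overlap.

The {\em waste} $w_y$ is the volume of $y$ covered by no body, plus the number of joints and the penalties located in $y$.
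By (M1) and (M2),
\begin{equation}
\label{eq:lower}
H_y\geq\beta(w_y-\eps_1).
\end{equation}
Here $\eps_1$ can be made as small as we like by decreasing $\eps$, $h_0$ and $r$.
Fill the torus with a standard tiling using (M4), and let each sphere move by $r^3$.
Since $\log(1/r)=o(\beta)$, this gives
\begin{equation}
\label{eq:Z}
\log Z\geq-\beta\eps_1n^3 .
\end{equation}

\begin{lemma}
\label{lem:tension}
There are absolute constants $\tau,\xi>0$ such that the following holds for every $L$ and all small $\eps$.
If less than $\tau$ of a cube of side $2$ is uncovered, then bodies of one type cover all but $1/10$ of its volume.
\end{lemma}

\begin{proof}
The bodies are almost disjoint, and each has volume at least $c$ times the cube of its diameter.
So boundedly many of them meet the cube.
Their boundaries there lie within $\xi$ of boundedly many faces of their own type.
These bounds do not depend on $L$.

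Take a sequence of counterexamples with $\tau,\xi,\eps\to0$.
Along a subsequence, the faces converge, and the regions covered by the two types converge in measure to a partition of the cube.
The indicator of one of its parts is locally constant outside finitely many faces of type $1$.
It is also locally constant outside finitely many faces of type $2$.
By (T1), it is locally constant outside a closed set of dimension at most $1$, which does not disconnect the cube.
So it is constant, a contradiction.
\end{proof}

From now on, distances between cells are counted in cells, for the supremum norm, and $D=20$.
Call $y$ {\em clean} if the total waste within distance $2D$ is at most $\eps_0$.
For $\eps_0<1$, this excludes joints and fragments.
By (T2), a tiling of a large cube by tiles coincides with a crystal.
By compactness, we can thus choose $\eps_0$, depending only on $L$, so that the following holds for small $\eps$.
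Within distance $D$ of a clean cell, the molecules correspond to the tiles of a single crystal, up to displacements much smaller than the margin of the joints.
We {\em label} the clean cell by the type of this crystal.

We write $C_*$ for constants which may depend on $L$ and $\eps_0$, but not on $\eps$.

\subsection{Gluing}

Let $(\omega_k)$ be packings of the torus, and let $\sigma$ assign an index to each cell.
The {\em patchwork} consists, for each $y$, of the spheres of $\omega_{\sigma(y)}$ centered in $y$.
It need not be a packing.
Its {\em seam} $Y$ is the set of cells around which $\sigma$ is not constant up to distance $D$.
For a type $i$, let
$$
\psi^i_y=CL+CL^2\,\mathbf 1\{y\textrm{ is not labelled }i\}+C_*\sum_{|x-y|\leq2D}w_x .
$$

\begin{lemma}
\label{lem:gluing}
By removing and adding spheres within five cells of $Y$, one can turn the patchwork into a packing $\omega'$ such that, for either type $i$,
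$$
H(\omega')\leq\sum_yH_y(\omega_{\sigma(y)})+\beta\sum_{y\in Y}\psi^i_y(\omega_{\sigma(y)}).
$$
This remains true if each added sphere is moved by at most $r^3$.
\end{lemma}

\begin{proof}
Each cell is considered in its own packing $\omega_{\sigma(y)}$.
Keep the objects located outside $Y$, with their frames, and remove everything else.
An object extends over at most three cells, so objects kept from different packings do not meet.

Let $y\in Y$ be clean, and let $\Gamma$ be its crystal.
Declare a side inherited if the cell behind it is not in $Y$, matched if that cell is in $Y$ and has the same label, and open otherwise.
Behind an inherited side, the kept molecules belong to the same crystal $\Gamma$.
Take the piece built with those tiles of $\Gamma$ whose molecules were removed, and insert the molecule of a suitable joint, using (M4).
These joints are disjoint from each other and from the kept molecules, fragments and their frames.
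Remove the loose parts and the other frame spheres that they overlap.

Far from $Y$, the terms of $\sum_ye_y$ are unchanged.
Near $Y$, the terms which disappear are at least $-C$ per cell, by (M2).
Consider the volume left uncovered.
Besides what was already uncovered, a clean cell of $Y$ leaves at most $CL$ along its edges and $CL^2$ per open side.
One of the two cells of an open side is not labelled $i$, and we charge the side to it.
A cell of $Y$ which is not clean leaves at most $CL^3$, and this is at most $C_*$ times the waste around it.
Each new joint adds at most $2$.
By (M3), the removals cost at most $C$ per cell of $Y$ plus $C$ times the nearby waste, when $\eps$ is small.
Bonds between old and new spheres only lower the energy.
Finally, $\sum_yG_y$ changes by $o(\beta)|Y|$, by Lemma~\ref{lem:solvent}.
\end{proof}

So a seam within one phase costs $O(L)$ per cell, whereas an interface between the phases will cost a multiple of $L^2$.

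%%%%%%%%%%%%%%%%%%%%%
\section{Phase separation}
\label{sec:peierls}

\subsection{Dead leaves}

For a set $S$ of cells, let $\partial S$ be the set of cells within distance $D$ of both $S$ and its complement.
We write $\mathbb P$ for the law of the packing, and $\Ent$ for relative entropy.

\begin{lemma}
\label{lem:leaves}
Let $\mathcal E$ be an event of positive probability, and let $\nu=\mathbb P(\,\cdot\mid\mathcal E)$.
There are numbers $f_y\leq-\nu(H_y)$, with sum $\log Z+\log\mathbb P(\mathcal E)$, such that for every non-empty $S$ and either type $i$,
$$
\sum_{y\in S}f_y\leq\frac{|S|}{n^3}\log Z+2\beta\,\nu\Big(\sum_{y\in S\cap\partial S}\psi^i_y+\frac{|\partial S|}{|S|}\sum_{y\in S}\psi^i_y\Big).
$$
\end{lemma}

\begin{proof}
Order the cells.
Let $d_y\geq0$ be the mean entropy, relative to $\mathbb Q$, of the content of $y$ given the contents of the earlier cells, under $\nu$.
Set $f_y=-d_y-\nu(H_y)$.
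The chain rule gives $\sum_yd_y=\Ent(\nu|\mathbb Q)$, whence the value of $\sum_yf_y$.
Conditioning on fewer cells decreases these entropies.
So the marginal of $\nu$ on any set $V$ of cells has relative entropy at most $\sum_{y\in V}d_y$.

Let $t_1,t_2,\ldots$ be independent uniform translations of the grid of cells.
Let $\sigma(y)$ be the first $k$ such that $y\in S+t_k$.
Then $\bar y=y-t_{\sigma(y)}$ is uniform in $S$.
Given the $t_k$, let the $\omega_k$ be independent samples of $\nu$, translated by $t_k$.
Their patchwork has relative entropy at most $\sum_yd_{\bar y}$.

Apply Lemma~\ref{lem:gluing}, and move each added sphere uniformly within distance $r^3$.
This raises the relative entropy by at most $o(\beta)|Y|$.
To see it, compare with the following operation within five cells of $Y$: remove each sphere with probability $1/2$, and add a Poisson process of intensity $1/2$.
That operation preserves $\mathbb Q$.
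Ours has a density at most $\exp(O(|Y|\log(1/r)))$ with respect to it, since a cell holds boundedly many spheres.
The claim follows from the chain rule and the data processing inequality.

Every law $\nu'$ satisfies $\log Z\geq-\Ent(\nu'|\mathbb Q)-\nu'(H)$.
Hence
$$
\log Z\geq\sum_yf_{\bar y}-2\beta\sum_{y\in Y}\nu(\psi^i_{\bar y}).
$$
We now average over the $t_k$.
The first sum has mean $\frac{n^3}{|S|}\sum_Sf$.
If $y\in Y$, the first translate $S+t_k$ which comes within distance $D$ of $y$ satisfies $y-t_k\in\partial S$.
Each value of $y-t_k$ has probability at most $1/|S|$.
Either this translate contains $y$, and $\bar y\in S\cap\partial S$.
Or it does not, which has probability at most $|\partial S|/|S|$, and $\bar y$ is then still uniform in $S$.
This gives the lemma.
\end{proof}

\subsection{The Peierls argument}

Group the cells into cubic {\em blocks} of $M^3$ cells, and let $n$ be a multiple of $M$.
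The constants are chosen in the following order.
First come small absolute constants $\kappa$ and $\eta=\kappa^{3/2}$.
Then come $L$ large, the joints, $\eps_0$ and $C_*$.
Then we take $M$ large, $\zeta$ small and $\eps_1\ll\zeta$.
Finally come $h_0$, $\eps$, the mixture and $r$.

\begin{proposition}
\label{prop:pure}
With probability tending to $1$ as $n\to\infty$, the total waste is at most $\zeta n^3$ and at least $89\%$ of the cells have the same label.
\end{proposition}

\begin{proof}
By \eqref{eq:lower} and \eqref{eq:Z}, the waste exceeds $\zeta n^3$ with probability at most $e^{-\beta(\zeta-2\eps_1)n^3}$.
If it does not, at least $99\%$ of the cells are clean.
It thus suffices to consider {\em mixed} packings: those with waste at most $\zeta n^3$ in which each label occupies at least $10\%$ of the cells.

\emph{Good blocks.}
A block is {\em heavy} if its waste exceeds $\kappa\tau L^2M^2$.
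It is {\em good} if none of the $27$ blocks around it, itself included, is heavy.
Otherwise it is {\em bad}.

Inside these $27$ blocks around a good one, let $U_i$ be the union of the unit cubes more than $90\%$ covered by type $i$.
By Lemma~\ref{lem:tension}, the perimeter of $U_1$ and the volume outside $U_1\cup U_2$ are at most $C\kappa L^2M^2$.
By the relative isoperimetric inequality in a cube, one of the $U_i$ fills all but a volume $C\kappa^{3/2}L^3M^3+CL^2M^2$.
Moreover, at most $C_*M^2$ of these cells are not clean.
So there is a type $i$, the type of the good block, such that
\begin{equation}
\label{eq:minority}
\textrm{at most }C\kappa^{3/2}M^3+C_*M^2\textrm{ cells of the $27$ blocks are not labelled }i.
\end{equation}
Good blocks which share a vertex have the same type.
Let $A_i$ be the set of good blocks of type $i$.
In a mixed packing, the bad blocks form a fraction at most $C_*\zeta$ of all blocks, and each $A_i$ at least $9\%$.

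\emph{Contours.}
A {\em contour} is a connected component of bad blocks, two blocks being adjacent if they share a vertex.
Its {\em diameter} is the side, in blocks, of the smallest cube which contains it.
Let $\ell=n/M$.
For a power of two $m\leq\ell/4$, call a contour {\em long} if its diameter is at least $m$, and {\em short} otherwise.
Let $V$ be the union of the long contours, and $N_m$ its number of blocks.

The faces between a short contour $\Gamma$ and $A_i$ form a cycle modulo $2$.
It bounds a set $I_{\Gamma,i}$ of blocks inside the cube containing $\Gamma$.
Each block of this set is in a row which meets $\Gamma$, so $|I_{\Gamma,i}|$ is at most $|\Gamma|$ times the diameter.
Also, $I_{\Gamma,1}\triangle I_{\Gamma,2}=\Gamma$.
Let $S_i$ be the symmetric difference of $A_i$ and all the $I_{\Gamma,i}$.

The sets $S_1$, $S_2$ and $V$ partition the torus.
Indeed, their indicators add up to $1$ modulo $2$.
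A long contour cannot cross the boundary of an $I_{\Gamma,i}$ and is too wide to lie inside, so it meets neither $S_1$ nor $S_2$.
Each boundary face of $S_i$ separates a block of $A_i$ from a block of $V$.
Hence $S_1\cap S_2$ has no boundary.
It is not the whole torus, because of the sum modulo $2$, so it is empty.

Suppose that $N_{m'}\leq\eta\ell^3/m'^2$ for all powers of two $m'<m$.
Then $S_i$ differs from $A_i$ by at most $\sum_{m'<m}2m'N_{m'}\leq4\eta\ell^3$ blocks.
If the inequality also held up to the largest allowed $m$, we would have $N_m\leq64\eta\ell<m$ for it.
There would be no long contour, and some $S_i$ would be the whole torus, which is impossible in a mixed packing.
We can thus take the smallest $m$ such that
$$
N:=N_m>\eta\ell^3/m^2 .
$$
In particular $N\geq16\eta\ell$.
The set $V$ has at most $N/m$ components, and $S_1,S_2$ are determined by $V$ and a type for each of its faces.
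Given $m$ and $N$, the number of possible triples $(V,S_1,S_2)$ is therefore at most
$$
C^N\big(e\ell^3m/N\big)^{N/m}\leq(C/\eta)^N .
$$

\emph{Choosing where to cut.}
For an integer $j\in[M/4,M/2]$, let $S_i^j$ be the set of cells of $S_i$ at distance more than $j$ from its complement.
It contains at least $7\%$ of the cells, and $|\partial S_i^j|\leq CM^2N$.
The set $\partial S_i^j$, enlarged by $2D$, lies in the blocks around the blocks of $A_i$ which border $V$.
Each cell belongs to $\partial S_i^j$ for boundedly many $j$.
By \eqref{eq:minority} and the bound on the waste of these blocks, averaging over $j$ gives a value for which
$$
\sum_{i}\sum_{y\in\partial S_i^j}\psi_y^i\leq N\big(CLM^2+C\kappa^{3/2}L^2M^2+C_*M\big).
$$
The mean of $\psi^i$ over $S_i^j$ is at most $CL+CL^2(\kappa^{3/2}+\eta)+C_*/M+C_*\zeta$.
Multiplied by $|\partial S_i^j|$, it obeys a bound of the same form.
By the order in which the constants were chosen, both bounds are smaller than $\Delta N/100$, where
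$$
\Delta=\kappa\tau L^2M^2/27 .
$$

Let $W$ be the set of cells outside $S_1^j\cup S_2^j$, so that $|W|\leq27M^3N$.
Each block of $V$ is adjacent or equal to a heavy block, which also lies in $V$.
The waste in $W$ is thus at least $\Delta N$.

\emph{Conclusion.}
Let $\mathcal E$ be the event that the packing is mixed and leads to given $m$, $V$, $S_1$, $S_2$ and $j$.
Apply Lemma~\ref{lem:leaves} to $S_1^j$ and to $S_2^j$.
On $W$, use \eqref{eq:lower} and \eqref{eq:Z}:
$$
\sum_{y\in W}f_y\leq\frac{|W|}{n^3}\log Z+2\beta\eps_1|W|-\beta\Delta N .
$$
Add the three inequalities.
The terms in $\log Z$ cancel, and for small $\eps_1$ we are left with
$$
\mathbb P(\mathcal E)\leq e^{-\beta\Delta N/2}.
$$
For large $\beta$, the sum over $m$, $j$, $N\geq16\eta\ell$ and the triples tends to $0$.
\end{proof}

On the event of Proposition~\ref{prop:pure}, there are at least $0.88$ tile molecules of one type per unit volume, and at most $0.12$ of the other.

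\subsection{Proof of Theorem~\ref{th:first}}

The parameter $h$ multiplies the activity of the root of the tile of type $1$ by $e^{\beta h}$.
Let
$$
P(h)=\lim_{n\to\infty}\frac{\log Z}{\beta n^3L^3}.
$$
Up to a constant factor and an additive constant, this is the pressure of the whole mixture, solvent included.
It is convex, and $P'(h)$, where it exists, is the limiting density of this root species.
By (M5) and Proposition~\ref{prop:pure}, $P'$ takes no value in $(0.15,0.85)$ on $[-h_0,h_0]$.

Choose $\eps$ and $r$ small compared with $h_0$, so that the errors at $h=0$ are below $h_0/20$ per unit volume.
Then \eqref{eq:lower} gives $P(0)\leq h_0/20$.
The two standard tilings give $P(h_0)\geq h_0-h_0/20$ and $P(-h_0)\geq-h_0/20$.
So $P'$ is at most $0.1$ somewhere in $(-h_0,0)$, and at least $0.9$ somewhere in $(0,h_0)$.
Being monotone, it jumps over $(0.15,0.85)$ at some point.

Taking limits of Gibbs measures from each side yields two translation-invariant Gibbs measures at this point.
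The density of the root is at most $0.15$ in one and at least $0.85$ in the other.
By the same argument, the roots of type $2$ have density at least $0.85$ in the first and at most $0.15$ in the second, so the compositions differ.
All this holds for every small $r$ and all radii within $r^3$ of the nominal ones, which is an open set.

\subsection{Proof of Theorem~\ref{th:chiral}}

Let $\chi(B)$ be the number of tile molecules of type $1$ located in a set $B$, minus the number of type $2$.
It is a local function of the packing.
It is preserved by orientation-preserving isometries, and changes sign under the others.

By Proposition~\ref{prop:pure}, the mean of $|\chi|$ for a whole large torus is at least $0.7$ times its volume.
By translation invariance and the triangle inequality, $\mathbb E|\chi(B)|\geq0.7\vol(B)$ for every cube $B$.
This passes to a local limit of the full mixture, which is a translation-invariant Gibbs measure.
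By the ergodic theorem, $\chi$ has a non-zero mean in one of its ergodic components.

Average this component over all rotations.
The result is a Gibbs measure which is invariant under orientation-preserving isometries, and in which $\chi$ has the same non-zero mean.
It is therefore invariant under no orientation-reversing isometry.

We may vary $r$ and $z$ slightly, the other radii by less than $r^3$, and each $z_ie^{-u_i+\beta\mu_i}$ between $1/2$ and $2$.
This describes an open set of parameters.

\appendix
%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Lemma~\ref{lem:routing}}
\label{sec:routing}

\paragraph{Straight lines.}
Take the radius of the balls as the unit.
Start from a regular tetrahedron $v_0v_1v_2v_3$ of edge $2$, and set
$$
v_{n+4}=\tfrac23(v_{n+1}+v_{n+2}+v_{n+3})-v_n .
$$
This is the Boerdijk--Coxeter helix \cite{Boe52}.
The points $(3v_{n-1}+4v_n+3v_{n+1})/10$ are the projections of the $v_n$ on its axis.
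They advance by the vector with barycentric coordinates $(-3,-1,1,3)/10$, whose length is $\sqrt{2/5}$.
In particular $|v_{n+k}-v_n|>2$ for $k\geq4$.
Each step turns around the axis by $\arccos(-2/3)$.
This is an irrational multiple of $\pi$, because $-4/3$ is not an algebraic integer.
The distance from $v_n$ to the axis is $\sqrt{27/25}$, which is less than $0.64$ times the height $\sqrt{8/3}$ of the tetrahedron.

\paragraph{Corners.}
Let $x_2,x_3$ be the barycentric coordinates attached to $v_2,v_3$.
The above gives
$$
x_2(v_n)\geq\frac{n+2}{10}-0.64,\qquad x_3(v_n)\geq\frac{3(n-1)}{10}-0.64 .
$$
For $n=3,4,5$, the values of $x_3(v_n)$ are $1$, $2/3$ and $10/9$.
So $x_3(v_n)\geq2/3$ for all $n\geq3$, and these $v_n$ are at distance more than $1$ from the plane $v_0v_1v_2$.
Reflecting the half-helix in this plane thus yields a chain without overlap or extra tangency.
Its axis turns by $\theta=\arccos(1/5)$, and the handedness of the helix changes.

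We also have $x_2(v_2)=1$, $x_2(v_4)=2/3$ and $x_2(v_n)\geq0.06$ for $n\geq5$.
The reflected vertices satisfy $x_2(v_n')=x_2(v_n)+\frac23x_3(v_n)$.
All the vertices other than $v_0,v_1,v_3$ therefore lie on one side of the plane $v_0v_1v_3$, at a distance bounded below.
For large $R$, a sphere of radius $R$ tangent to these three balls from the other side avoids all the other balls.
This is how ballasts are attached.
Both arms of the corner leave this plane transversally.

\paragraph{Routing.}
Return to the scale of the lemma.
Call a polygonal line {\em admissible} if it turns by $\theta$ at each vertex.
Place a short copy of the above corner against each $B_j$, in the position of attachment.
We join these corners one after the other by an admissible line in the connected open set $O\setminus\bigcup B_j$.
To respect the handedness, we use an odd number of turns between consecutive corners.

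This is possible for the following reason.
Any direction can be reached from any other in exactly three turns, and also in exactly four.
So there are sequences of directions with prescribed ends and parity which positively span $\R^3$.
With such a sequence, any small displacement is achieved by a small admissible line.
These can be concatenated along any path.

Now perturb the line, letting the $B_j$ follow their corners.
Each direction can move on a circle around the previous one, and this circle lies in no plane through the origin.
So we may assume that no three directions are coplanar.
Two non-consecutive segments can then meet only if the lengths of the segments between them satisfy a non-trivial linear equation.
For generic lengths, the line is thus simple.
It meets the $B_j$ only at their corners.

Finally, replace each segment by a helix of balls of radius $1/R$, and each vertex by a reflection.
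Adding a step to a helix rotates the next one around it by an irrational angle.
With $o(R)$ extra steps, we can thus approach the required directions as closely as we like.
The chain and the ballasts then converge to the line and the $B_j$ as $R\to\infty$.
Overlaps near the vertices have been ruled out above, and elsewhere the limit figure keeps a positive distance from itself.

%%%%%%%%%%%%%%%%%%%%%
\end{document}
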